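# Klartag's bound for cyclotomic ideal lattices and their duals

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $d=\varphi(m)$. We show that $\mathbb Q(\zeta_m)$ has an ideal lattice $\Lambda\subset\mathbb R^d$ such that $\Lambda$ and its dual both have packing density $\gg md\,2^{-d}$. For primorial $m$, both densities are
$$\gg d^2\log\log d\,2^{-d}.$$
This improves the Gargava–Viazovska bound for ideal lattices by a factor of order $d$. The same result holds for modules of every fixed rank, which removes the growing-rank hypothesis of Abuya–Gargava–Zhao. The proof uses a constrained Brownian motion in the volume-preserving diagonal scalings.

## 1. Introduction

For a lattice $\Lambda\subset\mathbb R^d$, write $\lambda_1(\Lambda)$ for its minimum distance, $\Lambda^*$ for its dual, and
$$\delta(\Lambda)=2^{-d}\,\frac{\operatorname{vol}B_{\lambda_1(\Lambda)}}{\operatorname{covol}\Lambda}$$
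for its packing density. Here $B_R$ is the Euclidean ball of radius $R$. Let $\Delta_d^L$ be the supremum of $\delta(\Lambda)$.

The recent lower bounds for $\Delta_d^L$ use cyclotomic modules whose rank tends to infinity, and they make no assertion about the dual lattice. We show that rank one suffices and that the dual can be made equally dense.

### 1.1 Previous results

The closest earlier results are the following.

1. Venkatesh [V] used modules of rank two over $\mathbb Z[\zeta_m]$ to obtain density $\gg m2^{-d}$. For primorial $m$, this is of order $d\log\log d\,2^{-d}$. Gargava and Viazovska [GV] reached the same order with ideal lattices, by proving a mean value theorem for them.

2. Klartag [K] proved $\Delta_d^L\gg d^22^{-d}$ by letting a lattice-free ellipsoid evolve randomly.

3. Abuya, Gargava and Zhao [AGZ] ran Klartag's process on cyclotomic modules of rank $\lceil(\log\varphi(m))^4\rceil$. They obtained $d^2\log\log d\,2^{-d}$ in infinitely many dimensions. They report that their attempt in rank two seemed to give a weaker bound, and that they let the rank grow to compensate.

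4. Gargava, Gröbner and Simkin [GGS] extended that bound to all large dimensions by gluing cyclotomic components, again of growing rank.

5. Lattices with dense duals arise from the Conway–Thompson theorem on unimodular lattices [MH] and from the symplectic lattices of Buser and Sarnak [BS]. Autissier [A] introduced cyclotomic symmetry in the symplectic setting, obtaining the order $d\log\log d\,2^{-d}$ in infinitely many dimensions.

### 1.2 Main theorem

Module lattices are defined in Section 2.1. Those of rank one are called ideal lattices.

**Theorem 1.1.** *For every integer $r\ge1$ there is a constant $c_r>0$ with the following property. For every $m\ge3$ there is a module lattice $\Lambda$ of rank $r$ over $\mathbb Z[\zeta_m]$, of dimension $d=r\varphi(m)$, such that*
$$\min\{\delta(\Lambda),\delta(\Lambda^*)\}\ge c_r\,md\,2^{-d}.$$

**Corollary 1.2.** *In infinitely many dimensions $d$ there is a cyclotomic ideal lattice $\Lambda$ with*
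$$\min\{\delta(\Lambda),\delta(\Lambda^*)\}\gg d^2\log\log d\,2^{-d}$$
*and*
$$\lambda_1(\Lambda)\lambda_1(\Lambda^*)\ge\frac{d+5\log d+2\log\log\log d-O(1)}{2\pi e}.$$

The second inequality is a lower bound for the Bergé–Martinet constant, which is the supremum of $\lambda_1(\Lambda)\lambda_1(\Lambda^*)$.

These results fall short of improving the order of the lower bound for $\Delta_d^L$ itself. What is new is that the order found in [AGZ, GGS] is attained in every fixed rank, and by a lattice and its dual simultaneously.

### 1.3 Proof strategy

We begin with a random module lattice and rescale its components at the complex places by factors $e^{t_j/2}$, where $\sum_jt_j=0$. The dual is then rescaled by $e^{-t_j/2}$.

Expand the squared length of a vector in powers of $t$. The linear term can have either sign, and it enters with opposite signs for the lattice and its dual. The quadratic term is positive for both. We let $t$ perform a Brownian motion and freeze the linear term of a vector when it reaches a barrier. As long as few directions are frozen, the quadratic term lengthens every short vector of both lattices, including the frozen ones.

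The constrained motion is the edge walk of Lovett and Meka [LM]. Its use for packings and the estimate for the number of contacts are due to Klartag [K]. Counting contacts by cyclotomic orbits is the idea of [AGZ]. Our changes are the condition $\sum_jt_j=0$ and the use of the quadratic term, vector by vector, in place of the drift of a determinant.

In rank one, Siegel's formula is unavailable. Following [GV], we combine Hecke's unfolding with subconvexity. We need non-radial test functions, so we prove the required inequality in full.

### 1.4 A toy computation illustrating the trace condition

This subsection is motivation and is not used later. Put $n=d/2$. Let $a_j$ be $n$ times the fraction of the squared length of a vector that lies at the $j$-th place. For a typical vector,
$$\sum_ja_j^2\approx(r+1)n,\qquad\sum_j(a_j-r)^2\approx n.$$
After time $T$, the quadratic term multiplies the density by about $e^{nT/2}$. If the linear term $\sum_ja_jt_j$ has variance $\sigma^2$, then about $e^{\sigma^2/2}$ orbits reach the barrier. We can afford of order $n$ of them.

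For Brownian motion in all coordinates, $\sigma^2\approx(r+1)nT$, so the gain is only $n^{1/(r+1)}$. On the hyperplane $\sum_jt_j=0$, we may replace $a_j$ by $a_j-r$. Then $\sigma^2\approx nT$, and the gain is $n$. Thus the loss in bounded rank comes from one direction, the dilations, which do not change the density at all.

## 2. Module lattices and Haar averaging

Throughout, $r$ is fixed. Constants $c,C$ and implied constants may depend on $r$. We assume that $m$ is sufficiently large. The finitely many remaining cases of Theorem 1.1 follow by decreasing $c_r$.

### 2.1 Module lattices and the cyclic action

Let $K=\mathbb Q(\zeta_m)$ and $\mathcal O=\mathbb Z[\zeta_m]$, and put
$$s=\varphi(m)/2,\qquad n=rs,\qquad d=2n.$$
Since $m\le2\varphi(m)^2$, we have $\log m=O(\log n)$.

Choose embeddings $\sigma_1,\dots,\sigma_s$ of $K$, one from each conjugate pair. They identify
$$V=(K\otimes\mathbb R)^r=\bigoplus_{j=1}^s\mathbb C^r.$$
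Write $x=(x_1,\dots,x_s)$ and give $V$ the norm $|x|^2=\sum_j|x_j|^2$.

A *module lattice of rank $r$* is a full lattice in $V$ stable under $\mathcal O$. Because $\mathcal O$ is closed under complex conjugation, the dual of a module lattice is a module lattice. The group $\mu_m$ of $m$-th roots of unity acts freely on $V\setminus\{0\}$ and preserves each $|x_j|$.

### 2.2 The mean value inequality

Call a Borel function $f:V\setminus\{0\}\to[0,1]$ *admissible* if:

- it depends only on $|x_1|,\dots,|x_s|$;
- it is nonincreasing along every ray from the origin;
- it vanishes when $|x|^2>d$.

**Theorem 2.1.** *There are an absolute constant $C_0\ge1$ and a random module lattice $\Lambda$ of rank $r$ and covolume one with the following property. For $L=\Lambda$ and for $L=\Lambda^*$, every admissible $f$ satisfies*
$$\mathbb E\sum_{0\ne x\in L}f(x)\le C_0\int_Vf(x)\,dx+e^{-d}.$$

*Proof for $r\ge2$.* Let $g$ be Haar distributed in $\mathrm{SL}_r(K\otimes\mathbb R)/\mathrm{SL}_r(\mathcal O)$, and let $\Lambda$ be $g\mathcal O^r$ rescaled to covolume one. Siegel's formula over $K$ [AGZ, Theorem 2.1] states that
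$$\mathbb E\sum_{0\ne x\in\Lambda}f(x)=\int_Vf$$
for every nonnegative Borel function $f$.

The map $g\mapsto(\bar g^{\,T})^{-1}$ is an automorphism preserving $\mathrm{SL}_r(\mathcal O)$, so it preserves the probability measure. The different of $K$ is principal. Hence $\Lambda^*$ is distributed as the image of $\Lambda$ under a fixed volume-preserving linear map, and it satisfies the same formula. ∎

The next section treats $r=1$.

## 3. Averaging over ideal lattices

In this section $r=1$, so $d=\varphi(m)$. Let $D_K$, $h_K$, $R_K$ and $w_K$ be the absolute discriminant, class number, regulator and number of roots of unity of $K$. Let $\rho$ be the residue of $\zeta_K$ at $1$, and put $Y=2^{-s}\sqrt{D_K}$. The class number formula reads
$$\frac{w_K}{h_KR_K}=\frac{\pi^s}{\rho Y}.\tag{1}$$

The function $\zeta_K$ is a product of $d$ primitive Dirichlet $L$-functions whose conductors divide $m$. We use two known bounds for a primitive character $\chi$ of conductor $q$. The first is Heath-Brown's hybrid bound [HB],
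$$L(\tfrac12+iy,\chi)\ll_\eta\bigl(q(1+|y|)\bigr)^{3/16+\eta}.\tag{2}$$
The second is $|L(1,\chi)|\gg_\eta q^{-\eta}$ for nonprincipal $\chi$, which for real characters is Siegel's theorem [MV, Chapter 11]. Together with $D_K=m^d\prod_{p\mid m}p^{-d/(p-1)}$, the second bound gives
$$\rho\ge m^{-o(d)},\qquad Y=m^{(1/2-o(1))d}.\tag{3}$$

### 3.1 Counting ideals

Let $A(X)$ be the number of nonzero ideals of $\mathcal O$ of norm at most $X$.

**Lemma 3.1.** *There is an absolute constant $C_0\ge1$ such that, for all $X>0$,*
$$A(X)\le C_0\,\rho X+m^{0.22d}X^{1/2}.$$

*Proof.* Put
$$g(v)=\int_{\mathbb R}e^{-y^8}e^{-iyv}\,dy.$$
This function is real and even. Shifting the contour shows that it decays faster than every exponential. Thus $k=g^2/\int g^2$ is an even probability density, and
$$\kappa(z)=\int_{\mathbb R}k(v)e^{zv}\,dv$$
is entire.

We have $\int g(v)e^{zv}\,dv=2\pi e^{-z^8}$. By the convolution theorem, $\kappa(\xi+iy)$ is a constant multiple of
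$$\int_{\mathbb R}e^{-(\xi+iu)^8}e^{-(y-u)^8}\,du.$$
For $|\xi|\le2$, the first factor is $O(e^{-u^8/2})$. Therefore
$$|\kappa(\xi+iy)|\le Ce^{-cy^8}\qquad(|\xi|\le2).\tag{4}$$

Define $W(x)=2\int_{\log x}^\infty k(v)\,dv$. It is nonnegative and is at least $1$ on $(0,1]$. Its Mellin transform is $2\kappa(z)/z$ for $\operatorname{Re}z>0$. Apply Mellin inversion on $\operatorname{Re}z=2$ and move the contour to $\operatorname{Re}z=1/2$. This gives
$$A(X)\le\sum_{\mathfrak b}W\!\left(\frac{N\mathfrak b}X\right)=2\kappa(1)\rho X+\frac1{2\pi i}\int_{(1/2)}\zeta_K(z)X^z\,\frac{2\kappa(z)}z\,dz.$$

Put $\theta=0.19>3/16$. By (2) and (4), the last term has absolute value at most
$$X^{1/2}C^dm^{\theta d}\int_{\mathbb R}(1+|y|)^{\theta d}e^{-cy^8}\,dy\le X^{1/2}C_1^d\,m^{\theta d}d^{\theta d/8}.$$
Since $d\le m$ and $9\theta/8<0.22$, the lemma follows for large $m$. ∎

### 3.2 Unfolding

Let
$$H=\Bigl\{u\in\mathbb R^s:\sum_ju_j=0\Bigr\},$$
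with measure $du=du_1\cdots du_{s-1}$. The vectors $(\log|\sigma_j(\epsilon)|^2)_j$, for $\epsilon\in\mathcal O^\times$, form a lattice of covolume $R_K$ in $H$.

*Proof of Theorem 2.1 for $r=1$.* Choose $\mathfrak a$ uniformly from a set of representatives of the ideal classes. Independently, choose $u$ uniformly from a fundamental domain of the unit lattice. Put
$$\Lambda=\bigl\{(c_{\mathfrak a}e^{u_j/2}\sigma_j(\alpha))_j:\alpha\in\mathfrak a\bigr\},\qquad c_{\mathfrak a}=(Y\,N\mathfrak a)^{-1/d}.$$
This lattice has covolume one.

Its dual is given by the same formula with $(\mathfrak a,u)$ replaced by $(\bar{\mathfrak a}^{-1}\mathfrak d^{-1},-u)$, where $\mathfrak d$ is the different. These data again run over class representatives and a fundamental domain. It therefore suffices to treat $\Lambda$.

Write $f(\nu,u)$ for the value of $f$ at points with $|x_j|^2=\nu^{1/s}e^{u_j}$. Thus $\nu=\prod_j|x_j|^2$, and polar coordinates give
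$$\int_Vf\,dx=\pi^s\int_H\int_0^\infty f(\nu,u)\,d\nu\,du.\tag{5}$$

Group the nonzero $\alpha\in\mathfrak a$ according to the integral ideal $\mathfrak b=\alpha\mathfrak a^{-1}$. The corresponding lattice vectors have $\nu=N\mathfrak b/Y$. Summing over units turns the fundamental domain into $H$, with multiplicity $w_K$. As $\mathfrak a$ varies, each nonzero integral ideal occurs once. By (1),
$$\mathbb E\sum_{0\ne x\in\Lambda}f(x)=\frac{\pi^s}{\rho Y}\int_H\sum_{\mathfrak b}f(N\mathfrak b/Y,u)\,du.\tag{6}$$

For fixed $u$, the superlevel sets of $f(\cdot,u)$ are intervals starting at zero. Applying Lemma 3.1 to each of them and integrating over the level gives
$$\sum_{\mathfrak b}f(N\mathfrak b/Y,u)\le\int_0^\infty f(\nu,u)\Bigl(C_0\rho Y+\tfrac12m^{0.22d}Y^{1/2}\nu^{-1/2}\Bigr)\,d\nu.$$
By (5), the right side of (6) is therefore at most
$$C_0\int_Vf\,dx+\frac{m^{0.22d}}{\rho Y^{1/2}}\int_{|x|^2\le d}\prod_j|x_j|^{-1}\,dx.$$
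The last integral is at most
$$e^d\left(\int_{\mathbb C}\frac{e^{-|z|^2}}{|z|}\,dz\right)^s=e^d\pi^{3s/2}.$$
By (3), the error term is at most $m^{(-0.03+o(1))d}$, which is less than $e^{-d}$ for large $m$. ∎

## 4. The stochastic argument

We return to an arbitrary fixed rank $r$. The hyperplane $H\subset\mathbb R^s$ now carries its Euclidean structure, and $\Pi$ denotes the orthogonal projection onto it.

### 4.1 Diagonal deformations

Fix $\varepsilon=1/(100C_0)$. For $0\ne x\in V$, define
$$h(x)=\log\frac{\operatorname{vol}B_{|x|}}{\varepsilon m},\qquad a_j(x)=n\frac{|x_j|^2}{|x|^2},\qquad q(x)=(a_j(x)-r)_j.$$
We call $h(x)$ the *height* of $x$. We have
$$\sum_ja_j(x)=n,\qquad q(x)\in H,\qquad|a(x)|^2=|q(x)|^2+rn.$$

Let $\mathcal X$ be the set of $\mu_m$-orbits in the disjoint union of $\Lambda\setminus\{0\}$ and $\Lambda^*\setminus\{0\}$. The functions $h$, $a$ and $q$ are defined on $\mathcal X$. Put $\iota(x)=1$ for orbits in $\Lambda$ and $\iota(x)=-1$ for orbits in $\Lambda^*$, and set
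$$b(x)=\iota(x)q(x).$$

For $t\in H$, let $D_tx=(e^{t_j/2}x_j)_j$. This map has determinant one and commutes with $\mathcal O$, and $(D_t\Lambda)^*=D_{-t}\Lambda^*$. After this deformation, the orbit $x\in\mathcal X$ has height
$$h_t(x)=h(x)+n\log\Bigl(\frac1n\sum_ja_j(x)e^{\iota(x)t_j}\Bigr).\tag{7}$$
Our goal is to find $\Lambda$ and $t$ such that $h_t(x)\ge\log n-O(1)$ for every $x\in\mathcal X$.

For admissible $f$, let $\bar f(h)$ be its average over the sphere of height $h$. Each orbit has $m$ elements, so Theorem 2.1 gives
$$\mathbb E\sum_{x\in\mathcal X}f(x)\le\frac1{50}\int_{\mathbb R}\bar f(h)e^h\,dh+e^{-d}.\tag{8}$$

### 4.2 An angular estimate

**Lemma 4.1.** *There is a constant $c_0>0$ such that, for $\omega$ uniform on the unit sphere of $V$ and $0\le u\le n$,*
$$\Pr\{|q(\omega)|>\sqrt n+4u\}\le Ce^{-c_0u}.$$

*Proof.* Let $G=(G_1,\dots,G_s)$ have independent Gamma coordinates of shape $r$ and scale one, and put $S=\sum_jG_j$. Representing $\omega$ as a normalized Gaussian vector shows that $q(\omega)$ has the law of $(n/S)\Pi G$.

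The Gamma law satisfies a Poincaré inequality, and so do its products, with the same constant. Hence every $1$-Lipschitz function $F$ satisfies
$$\Pr\{|F(G)-\mathbb EF(G)|>u\}\le Ce^{-cu};$$
see [L, Chapters 3 and 5]. Apply this to $|\Pi G|$, whose mean is at most $\sqrt{r(s-1)}\le\sqrt n$, and to $S/\sqrt s$. Outside an event of probability $Ce^{-cu}$,
$$|\Pi G|\le\sqrt n+u,\qquad S\ge n-u\sqrt n.$$

If $u\le\sqrt n/2$, these inequalities give
$$|q|\le\sqrt n\,\frac{1+u/\sqrt n}{1-u/\sqrt n}\le\sqrt n+4u.$$
If $u>\sqrt n/2$, use instead the Chernoff bound $\Pr\{S<n/2\}\le e^{-cn}\le e^{-cu}$. Outside the exceptional events, $|q|\le2\sqrt n+2u\le\sqrt n+4u$. ∎

### 4.3 Selection of a good lattice

Set
$$L_0=n^{1/10},\qquad L_1=n^{3/5},\qquad T=\frac{2\log n}n,\qquad B=\frac8{c_0},\qquad n'=(\sqrt n+2BL_0)^2.$$
Then $n'=n+O(n^{3/5})$, and so $n'T=2\log n+o(1)$.

Let $\Psi$ be the upper tail function of a standard Gaussian variable $Z$. For $\tau>0$, define
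$$N_\tau(\Lambda)=\sum_{\substack{x\in\mathcal X\\h(x)\le L_1}}\min\Bigl\{1,\,2\Psi\Bigl(\frac{h(x)}{\sqrt{n'\tau}}\Bigr)\Bigr\}.$$
This will bound the expected number of frozen orbits at time $\tau$.

**Lemma 4.2.** *There is a module lattice $\Lambda$ of rank $r$ and covolume one such that:*

1. *every $x\in\mathcal X$ has $h(x)>0$, and $\sum_{h(x)\le L_1}e^{-2h(x)}<1$;*
2. *every $x\in\mathcal X$ with $h(x)\le L_1$ satisfies $|q(x)|\le\sqrt n+B(h(x)+L_0)$;*
3. *$\int_0^T\sqrt{nN_\tau(\Lambda)}\,d\tau\le2$.*

*Proof.* Take $\Lambda$ at random as in Theorem 2.1. The ball $B_{\sqrt d}$ contains $[-1,1]^d$, so its volume exceeds $\varepsilon me^{L_1}$. The three test functions below are supported on $\{h\le L_1\}$ and are nonincreasing along rays. They are therefore admissible.

For (1), apply (8) to $\min\{1,e^{-2h}\}\mathbf 1_{\{h\le L_1\}}$. The expected sum is at most $1/25+o(1)$. If the sum is less than one, then both assertions of (1) hold. Thus (1) fails with probability at most $1/25+o(1)$.

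For (2), apply (8) to the indicator of
$$\bigl\{h\le L_1,\ |q|>\sqrt n+B(h^++L_0)\bigr\},\qquad h^+=\max\{h,0\}.$$
By Lemma 4.1, its spherical average is at most $Ce^{-2(h^++L_0)}$. Thus (2) fails with probability $o(1)$.

For (3), note that for every $\sigma>0$,
$$\int_{\mathbb R}\min\{1,2\Psi(h/\sigma)\}\,e^h\,dh=\mathbb Ee^{\sigma|Z|}\le2e^{\sigma^2/2}.$$
Hence (8) gives $\mathbb EN_\tau\le e^{n'\tau/2}/16$. By Jensen's inequality,
$$\mathbb E\int_0^T\sqrt{nN_\tau}\,d\tau\le\frac{\sqrt n}{n'}\,e^{n'T/4}=1+o(1).$$
Thus (3) fails with probability at most $1/2+o(1)$.

The three failure probabilities sum to less than one. ∎

Fix such a lattice. Call an orbit *near* if $h(x)\le L_0$, *intermediate* if $L_0<h(x)\le L_1$, and *far* otherwise. By Lemma 4.2, there are at most $e^{2L_0}$ near orbits, and each satisfies
$$|b(x)|^2\le n',\qquad|a(x)|^2\le(r+2)n.\tag{9}$$

### 4.4 The process and its contact orbits

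Let $W_\tau$ be a standard Brownian motion in $H$. Starting from $t(0)=0$, let
$$dt(\tau)=P_\tau\,dW_\tau.$$
A near orbit $x$ becomes *frozen* at the first time when $h(x)+\langle b(x),t(\tau)\rangle=0$. The operator $P_\tau$ is the orthogonal projection onto the subspace of $H$ perpendicular to $b(x)$ for all frozen $x$.

There are finitely many near orbits, so $P_\tau$ changes only finitely many times. The process is therefore defined by successive stopping times. By construction,
$$\langle b(x),t(\tau)\rangle\ge-h(x)\qquad\text{for every near orbit }x\text{ and all }\tau.\tag{10}$$

Let $k_\tau$ be the rank of $\Pi-P_\tau$. It is at most the number of frozen orbits.

For near $x$, the martingale $\langle b(x),t(\tau)\rangle$ has quadratic variation at most $n'\tau$. By the Dambis–Dubins–Schwarz theorem and the reflection principle, $x$ is frozen by time $\tau$ with probability at most $2\Psi(h(x)/\sqrt{n'\tau})$. Hence $\mathbb Ek_\tau\le N_\tau(\Lambda)$. Jensen's inequality and Lemma 4.2(3) give
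$$\mathbb E\int_0^T\sqrt{nk_\tau}\,d\tau\le2.\tag{11}$$

### 4.5 The quadratic gain

Put $\beta=n^{-9/20}$.

**Proposition 4.3.** *With positive probability, the vector $t=t(T)$ satisfies all of the following:*

1. *$\|t\|_\infty\le\beta$;*
2. *$\langle b(x),t\rangle\ge-h(x)/2$ for every intermediate orbit $x$;*
3. *$\sum_ja_j(x)t_j^2\ge2\log n-C$ for every near orbit $x$.*

*Proof.* We use the standard inequality for a continuous local martingale $M$ with $M_0=0$:
$$\Pr\Bigl\{\sup_{\tau\le T}|M_\tau|\ge y,\ \langle M\rangle_T\le v\Bigr\}\le2e^{-y^2/(2v)}.\tag{12}$$

Each coordinate $t_j$ has quadratic variation at most $T$. Thus the event
$$\mathcal G=\Bigl\{\sup_{\tau\le T}\|t(\tau)\|_\infty\le\beta\Bigr\}$$
fails with probability at most $2s\exp\bigl(-n^{1/10}/(4\log n)\bigr)=o(1)$. On $\mathcal G$, assertion (1) holds.

Next let $x$ be intermediate, with height $h$. Lemma 4.2(2) gives $|b(x)|^2\le2n+8B^2h^2$. Since $n^{1/10}<h\le n^{3/5}$,
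$$\frac{h^2}{8|b(x)|^2T}\ge\frac{c\min\{h^2,n\}}{\log n}\ge3h.$$
By (12) and Lemma 4.2(1), assertion (2) fails with probability at most
$$2\sum_{L_0<h(x)\le L_1}e^{-3h(x)}\le2e^{-L_0}=o(1).$$

Finally let $x$ be near, and write $a=a(x)$. Itô's formula gives
$$\sum_ja_jt_j(T)^2=M_T^x+\int_0^T\sum_ja_j(P_\tau)_{jj}\,d\tau,\qquad dM^x_\tau=2\sum_ja_jt_j\,dt_j.\tag{13}$$
On $\mathcal G$, (9) implies
$$\langle M^x\rangle_T\le4\beta^2|a|^2T=O(n^{-9/10}\log n).$$
By (12), the probability that $\mathcal G$ holds and $|M_T^x|\ge1$ is at most $e^{-n^{4/5}}$. There are at most $e^{2L_0}$ near orbits. Hence, with probability $1-o(1)$, we have $|M_T^x|<1$ for all of them.

It remains to estimate the drift in (13). The operator $Q_\tau=\Pi-P_\tau$ is an orthogonal projection of rank $k_\tau$. Its diagonal entries lie in $[0,1]$ and sum to $k_\tau$, so their squares sum to at most $k_\tau$. Since $\Pi_{jj}=1-1/s$, Cauchy–Schwarz and (9) give
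$$\sum_ja_j(P_\tau)_{jj}\ge n-r-\sqrt{(r+2)\,nk_\tau}.$$

By (11), with probability at least $1/2$ we have $\int_0^T\sqrt{nk_\tau}\,d\tau\le4$. This event does not depend on $x$. When it holds together with the preceding events, every near orbit satisfies
$$\sum_ja_j(x)t_j(T)^2\ge(n-r)T-4\sqrt{r+2}-1\ge2\log n-C.$$
All three assertions therefore hold with probability at least $1/2-o(1)$. ∎

### 4.6 Proof of the main theorem

Fix a realization $t=t(T)$ as in Proposition 4.3. We estimate the deformed height (7) for each kind of orbit.

If $x$ is far, then
$$h_t(x)\ge h(x)-n\beta\ge n^{3/5}-n^{11/20}\ge\log n.$$

If $x$ is intermediate, Jensen's inequality and $\sum_jt_j=0$ give
$$h_t(x)\ge h(x)+\langle b(x),t\rangle\ge h(x)/2\ge\log n.$$

If $x$ is near, use $e^y\ge1+y+y^2/2-|y|^3$. Together with (10) and Proposition 4.3, this yields
$$\sum_ja_j(x)e^{\iota(x)t_j}\ge n+\langle b(x),t\rangle+\frac12\sum_ja_j(x)t_j^2-n\beta^3\ge n+z,$$
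where $z=-h(x)+\log n-C$. Since $|z|\le2L_0$,
$$n\log(1+z/n)\ge z-z^2/n\ge z-1.$$
Hence $h_t(x)\ge\log n-C-1$.

Thus every nonzero vector $y$ of $D_t\Lambda$ or of its dual satisfies
$$\operatorname{vol}B_{|y|}\ge\varepsilon e^{-C-1}mn.$$
Both lattices have covolume one, and $n=d/2$. This proves Theorem 1.1. ∎

*Proof of Corollary 1.2.* Take $r=1$ and let $m$ run through the primorials. Mertens' theorem gives $m\gg d\log\log d$, which proves the first assertion.

For the second, normalize the covolume to one and put $U=c\,d^2\log\log d$, with $c$ small enough. Stirling's formula gives $\operatorname{vol}B_1\le(2\pi e/d)^{d/2}/\sqrt{\pi d}$. Therefore both $\lambda_1(\Lambda)^2$ and $\lambda_1(\Lambda^*)^2$ are at least
$$\Bigl(\frac U{\operatorname{vol}B_1}\Bigr)^{2/d}\ge\frac d{2\pi e}\,(\pi dU^2)^{1/d}\ge\frac{d+\log(\pi dU^2)}{2\pi e}.$$
Since $\log(\pi dU^2)=5\log d+2\log\log\log d+O(1)$, the result follows. ∎
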